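\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\def\defn#1{{\sf #1}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bI}{\mathbf I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
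\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[The Hurwitz action and twist families]{On the Hurwitz action and the monodromy of twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Twisting a local system on a curve by cyclic covers of degree $d$ with $m$ moving branch points yields a representation of a braid group. We show that for every semisimple integral local system and every $m\geq 2d+1$ its image contains an arithmetic subgroup of the largest possible semisimple group, and we prove the analogous statement modulo every prime not dividing $2d$. For quadratic twists of an irreducible system with infinite monodromy three points suffice, while two in general do not.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

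Braids act on tuples of elements of a group, a standard generator replacing two neighbouring entries $(a,b)$ by $(aba^{-1},a)$. This is the \defn{Hurwitz action}. Suppose that the group is an affine group $M\rtimes G$. Then forgetting the translation parts is equivariant, and the braids which fix a tuple in $G$ act on the fibre above it. Wegener \cite{Weg20} used this to prove Hurwitz transitivity for quasi-Coxeter elements in affine Coxeter groups. The fibre is a group of $1$-cocycles, so the action on it is also a monodromy representation. We apply the method to the monodromy of families of twists.

Let $Y$ be a closed connected oriented surface, $B\subset Y$ a finite nonempty set, $U=Y\setminus B$, and $T\subset U$ a set of $m$ points. Fix $d\geq 2$ and let $\Phi_d$ be the $d$-th cyclotomic polynomial. We call a local system $L$ of finite rank on $U\setminus T$ \defn{$d$-twisted} if all positive loops around points of $T$ act by one and the same automorphism $z$ of $L$, and $\Phi_d(z)=0$. The main example is
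$$Y=\PP^1,\qquad \infty\in B,\qquad L=L_0\otimes K_f,$$
where $L_0$ is any local system on $U$, $f$ is the monic polynomial with simple zeros at $T$, and $K_f$ is the Kummer system of $f^{1/d}$. Write $j\colon U\setminus T\to Y$ for the inclusion and put
$$P(L):=H^1(Y,j_*L).$$
Moving the points of $T$, with $Y$ and $B$ fixed, produces the \defn{monodromy group} $\Gamma\leq \GL(P(L))$ (see Section \ref{sec:twisted} for the definition). Over finite fields this group governs the statistics of twisted $L$-functions and of Selmer groups of quadratic twists.

If $L$ is semisimple over $k=\QQ$ or $k=\FF_\ell$, there is an evident upper bound for $\Gamma$. Let $\bI$ be the $k$-group of automorphisms of $P(L\oplus L^\vee)$ which preserve the cup product and commute with all endomorphisms of the local system $L\oplus L^\vee$. It embeds in $\GL(P(L))$ and contains $\Gamma$. Let $\bS$ be the derived group of its identity component. For absolutely irreducible $L$ this is $\SO(P(L))$, $\Sp(P(L))$ or $\SL(P(L))$, according as $L$ is symplectic, orthogonal or not self-dual.

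Katz \cite{Kat02} determined the Zariski closure of the monodromy for twists of an arbitrary irreducible sheaf, provided that $m$ is large compared with its rank. Two finer questions remain. Is $\Gamma$ arithmetic? This is the question of Griffiths and Schmid \cite{GS75} for these families. And is $\Gamma$ large modulo a given prime $\ell$?

For trivial $L_0$, arithmeticity is due to A'Campo \cite{AC79} if $d=2$, and to Venkataramana \cite{Ven14} if $d$ is arbitrary and $m\geq 2d+1$. The monodromy of cyclic covers modulo $\ell$ was studied recently by Rains \cite{Rai25} and Nesterov \cite{Nes26}. For other finite covers see \cite{Loo97,Loo21,Jai16,LLS24}. All these results concern local systems with finite monodromy. For quadratic twists of elliptic curves, Hall \cite{Hal08} proved that the monodromy modulo $\ell$ is large, and Ellenberg and Landesman \cite{EL23} treat abelian varieties. Their arguments need a lower bound on $\ell$ and a hypothesis of multiplicative reduction, which supplies a reflection in $\Gamma$. To our knowledge, both questions were open for general local systems.

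We answer both, with no hypothesis on the local monodromy along $B$ and with a bound on $m$ that does not depend on $Y$, $B$ or the rank. Our main results are as follows.

\begin{theorem}\label{thm:arith}
Let $L$ be a semisimple $d$-twisted local system over $\QQ$ which contains an invariant lattice. Assume that
\begin{enumerate}
\item[(a)] $m\geq 2d+1$, or
\item[(b)] $d=2$, $m\geq 3$, and no irreducible summand of $L$ has finite monodromy.
\end{enumerate}
Then $\Gamma$ contains a subgroup of finite index in $\bS(\ZZ)$.
\end{theorem}

If $L$ is of geometric origin, then the identity component of the Zariski closure of $\Gamma$ is semisimple \cite[4.2.9]{Del71}, so $\Gamma$ is commensurable with $\bS(\ZZ)$. In particular, the family of quadratic twists of any abelian variety over the function field of a complex curve has arithmetic monodromy once $m\geq5$. The number $3$ in (b) cannot be lowered, see Example \ref{ex:two}.

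\begin{theorem}\label{thm:modl}
Let $\ell\nmid 2d$ be a prime and let $L$ be a semisimple $d$-twisted local system over $\FF_\ell$. Assume that
\begin{enumerate}
\item[(a)] $m\geq 2d+1$, or
\item[(b)] $d=2$, $m\geq 3$, and no irreducible summand of $L$ has monodromy group $\{\pm1\}$.
\end{enumerate}
Then $\Gamma$ contains all unipotent elements of $\bS(\FF_\ell)$. In particular, if $L$ is absolutely irreducible and symplectic, then $\Gamma$ contains the kernel $\Omega(P(L))$ of the spinor norm on $\SO(P(L))$.
\end{theorem}

Both theorems come from one statement which needs no semisimplicity, Theorem \ref{thm:core}. That statement also classifies Hurwitz orbits. Let $\varphi\colon\pi_1(U\setminus T)\to G$ be an epimorphism which sends all positive loops around points of $T$ to a central element $z$ with $z^d=1$. For a $G$-module $M$, consider the epimorphisms $\pi_1(U\setminus T)\to M\rtimes G$ which lift $\varphi$ and send the loop around each puncture to an affine map having a fixed point in $M$. Let $\Lift(\varphi,M)$ be the set of these, up to conjugation by $M$. On the sphere they are generating tuples in $M\rtimes G$ with product one and prescribed linear parts.

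\begin{theorem}\label{thm:hurwitz}
Let $M$ be a finite $G$-module of order prime to $2d$ which is annihilated by $\Phi_d(z)$ and generated as an abelian group by $r\geq1$ elements. If $m\geq 2r(d+1)$, then the cup square induces a bijection from the set of orbits on $\Lift(\varphi,M)$ of the pure braids fixing $\varphi$ onto the group of coinvariants $(\Lambda^2M)_G$.
\end{theorem}

This is a statement of Conway--Parker type (compare \cite[Appendix]{FV91}). What is new is that the bound involves neither $|M|$ nor $G$.

Theorem \ref{thm:modl} yields the moments predicted by Poonen and Rains \cite{PR12} in the limit of a large constant field. Let $q$ be odd and let $A$ be a principally polarized abelian variety over $\FF_q(t)$ with good reduction outside a finite set $B\ni\infty$. Let $F_m$ be the variety of monic squarefree polynomials of degree $m$ with no zero in $B$, and let $A_f$ be the quadratic twist of $A$ by $f$.

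\begin{corollary}\label{cor:selmer}
Let $\ell\nmid 2q$ be a prime such that $A[\ell]$ is tamely ramified and is absolutely irreducible under the geometric fundamental group. Assume that $\ell$ is prime to the orders of the geometric component groups of the N\'eron models of the twists $A_f$, $f\in F_m$. Then for $1\leq s<(m-2)\dim A$,
$$\lim_{n\to\infty}\ \frac1{|F_m(\FF_{q^n})|}\sum_{f\in F_m(\FF_{q^n})}\bigl|\Sel_\ell\bigl(A_f/\FF_{q^n}(t)\bigr)\bigr|^s=\prod_{i=1}^s(1+\ell^i).$$
\end{corollary}

Under their additional hypotheses, Ellenberg and Landesman \cite{EL23} treat the harder limit in which $m\to\infty$ first; see also \cite{LL25}. We do not address that limit.

The proof follows the pattern of \cite[Section 7]{Weg20}. There the projected tuple is brought, by a theorem of Lewis and Reiner \cite{LR16}, into a form containing a pair $(t,t)$. Having product one, this pair can be carried around the other entries without disturbing them, and braids fixing the projected tuple then sweep out the fibre. Here the role of the pair is played by $d$ twisting points. Carried along a loop with trivial monodromy, they fix $\varphi$ and act on the fibre by an Eichler transformation. Two further ideas are borrowed. Lifted mapping classes acting as Eichler transformations over a group ring were used by Looijenga \cite{Loo97,Loo21} for finite covers. Producing unipotent elements from $d$ branch points, and concluding with two opposite unipotent radicals, is the strategy of Venkataramana \cite{Ven14}. The observation which admits infinite monodromy is that commutators with a loop around a twisting point have trivial monodromy. Consequently the loops along which we may move span the whole twisted homology.

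\bigskip
\noindent\textbf{Structure of the paper.} Section \ref{sec:twisted} describes the homology of a twisted local system and the action of braids on it. Section \ref{sec:eichler} contains the facts we need on Eichler transformations. In Section \ref{sec:blocks} we show that moving $d$ twisting points produces all Eichler transformations attached to them. From this we deduce Theorem \ref{thm:hurwitz} in Section \ref{sec:hurwitz}, and Theorems \ref{thm:arith} and \ref{thm:modl} and Corollary \ref{cor:selmer} in Section \ref{sec:main}.

\section{Twisted local systems and braid groups}\label{sec:twisted}

Fix a base point $y_0\in U\setminus T$ and put $\pi=\pi_1(U\setminus T,y_0)$. Let $\varphi\colon\pi\to G$ and $z$ be as in the introduction. The group $G$ may be infinite. Let $p\colon X\to U\setminus T$ be the associated connected cover, with $G$ acting on the left.

Let $\cB$ be the pure braid group of the $m$ points $T$ in $U\setminus\{y_0\}$. A braid extends to an isotopy of $Y$ fixing $B$ and $y_0$. The final homeomorphism $h$ acts on $\pi$, and hence on homomorphisms from $\pi$ to any group. On the sphere this is the Hurwitz action. As $h$ acts trivially on $\pi_1(U,y_0)$, the maps $\varphi\circ h_*$ and $\varphi$ differ by a homomorphism $\pi\to\la z\ra$. So the isotropy group $\cB_\varphi$ has finite index in $\cB$. For a braid in $\cB_\varphi$, the map $h$ has a unique lift to $X$ which fixes $p^{-1}(y_0)$ pointwise, and this lift commutes with $G$.

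Throughout, $k$ is either $\QQ$ or $\ZZ/N$ with $N$ prime to $2d$, and $R$ is a quotient ring of $kG$ such that
\begin{itemize}
\item $g\mapsto g^{-1}$ induces an anti-involution $a\mapsto a^*$ of $R$, and
\item $\Phi_d(z)=0$ in $R$.
\end{itemize}
Since $\Phi_d(1)$ divides $d$, the element $1-z$ is a unit of $R$. We put
$$H:=H_1(U\setminus T;R)=H_1\bigl(R\otimes_{\ZZ G}C_*(X)\bigr).$$
This left $R$-module carries the twisted intersection form, given on classes of cycles in $X$ by
$$\la x,y\ra=\sum_{g\in G}(x\cdot gy)\,g.$$
The form may be degenerate. It satisfies $\la ax,by\ra=a\la x,y\ra b^*$ and $\la y,x\ra=-\la x,y\ra^*$.

The group $\cB_\varphi$ acts on $H$ by $R$-linear isometries. Up to the end of Section \ref{sec:hurwitz} we write $\Gamma$ for its image in $\Aut_R(H)$. The monodromy group of the introduction is its image in $\GL(P(L))$, where $G$ is the monodromy group of $L$.

As $B\neq\emptyset$, the group $\pi$ is free on loops $\gamma_1,\dots,\gamma_b,\tau_1,\dots,\tau_m$, where $\tau_i$ follows a path to the $i$-th point of $T$, encircles that point, and returns. In what follows, $(M\otimes M')_G$ denotes coinvariants for the diagonal action. For $R$-modules we have $ax\otimes y=x\otimes a^*y$ in this group.

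\begin{proposition}\label{prop:homology}
\leavevmode
\begin{enumerate}
\item[(a)] The loops $\tau_i\tau_m^{-1}$ $(i<m)$ and $\gamma_j\tau_m\gamma_j^{-1}\tau_m^{-1}$ $(j\leq b)$ lift to closed curves in $X$, whose classes form an $R$-basis of $H$.
\item[(b)] For every $R$-module $M$ we have $H^1(U\setminus T;M)=\Hom_R(H,M)$. The subgroup $P(M)$ is additively generated by the maps $\la-,v\ra x$ with $v\in H$ and $x\in M$.
\end{enumerate}
\end{proposition}

\begin{proof}
The loops lie in $\ker\varphi$ because $z$ is central. The module $H$ is the kernel of the boundary map $R^{b+m}\to R$, which sends the lifted edges $\tilde\gamma_j$ and $\tilde\tau_i$ to $\varphi(\gamma_j)-1$ and $z-1$. As $z-1$ is a unit, forgetting the coefficient of $\tilde\tau_m$ is an isomorphism $H\to R^{b+m-1}$. The lifts of our loops are
$$\tilde\tau_i-\tilde\tau_m\qquad\text{and}\qquad(1-z)\tilde\gamma_j+(\varphi(\gamma_j)-1)\tilde\tau_m,$$
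which proves (a).

The sequence $0\to H\to R^{b+m}\to R\to0$ is split exact. Hence $H^1(U\setminus T;M)=\Hom_R(H,M)$ and $H_1(U\setminus T;M)=(H\otimes M)_G$. The group $P(M)$ consists of the classes which vanish on small circles around the punctures, so it is the image of $H^1_c\to H^1$. Poincar\'e duality identifies $H^1_c$ with $H_1$, and this map, up to sign, with $v\otimes x\mapsto\la-,v\ra x$.
\end{proof}

In these terms the cup product of $\la-,v\ra x$ and $\la-,w\ra y$ is, up to sign, $x\otimes\la v,w\ra y\in(M\otimes M)_G$.

\begin{remark}\label{rem:scalar}
In the main example, the monodromy of the family $L_0\otimes K_f$ along a braid differs from the action defined above by a power of $z$, the monodromy of $f(y_0)^{1/d}$. We prove Theorems \ref{thm:arith} and \ref{thm:modl} by exhibiting unipotent elements, each of which may be replaced by its $d$-th power. So they hold with either normalization.
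\end{remark}

\section{Eichler transformations}\label{sec:eichler}

The material of this section is standard. We give proofs because $R$ need not be semisimple and the form need not be nondegenerate. Let $e\in H$ be \defn{isotropic}, that is $\la e,e\ra=0$, and \defn{unimodular}, that is $\la y,e\ra=1$ for some $y\in H$. Then $Re$ is free of rank one. We write $e^\perp$ for the submodule $\{x\mid\la x,e\ra=0\}$.

\begin{definition}
For $v\in e^\perp$ the \defn{Eichler transformation} $E(e,v)$ is the map
$$x\mapsto x+\la x,e\ra v+\la x,v\ra e+\tfrac12\la x,e\ra\la v,v\ra e.$$
We put $\cE(e):=\{E(e,v)\mid v\in e^\perp\}$.
\end{definition}

\begin{lemma}\label{lem:eichler}
Let $v,w\in e^\perp$.
\begin{enumerate}
\item[(a)] $E(e,v)$ is an $R$-linear isometry, and $uE(e,v)u^{-1}=E(ue,uv)$ for every $R$-linear isometry $u$. For a unit $a$ we have $E(ae,v)=E(e,a^*v)$.
\item[(b)] $E(e,v)E(e,w)=E(e,v+w+\frac12\la w,v\ra e)$. In particular $E(e,v)^n=E(e,nv)$ and $[E(e,v),E(e,w)]=E(e,\la w,v\ra e)$, and $\cE(e)$ is a nilpotent group.
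\item[(c)] If $u$ is an $R$-linear isometry with $u(x)\in x+\la x,e\ra v+Re$ for all $x\in H$, then $u=E(e,v+ae)$ for some $a\in R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n_v(x)=\la x,e\ra v+\la x,v\ra e$. Then $\la n_vx,y\ra+\la x,n_vy\ra=0$, and
$$n_vn_w(x)=\la x,e\ra\la w,v\ra e,\qquad n_{ae}(x)=\la x,e\ra(a+a^*)e.$$
Hence $[n_v,n_w]=n_{\la w,v\ra e}$, and any product of three such maps vanishes. Since $E(e,v)=1+n_v+\frac12n_v^2$, parts (a) and (b) follow.

In (c) we have $E(e,-v)u(x)=x+\lambda(x)e$ for an $R$-linear map $\lambda\colon H\to R$. This is an isometry, so $\lambda(x)\la e,y\ra+\la x,e\ra\lambda(y)^*=0$ for all $x,y$. Choose $y$ with $\la y,e\ra=1$ and put $c=\lambda(y)$. Then $\lambda(x)=\la x,e\ra c^*$, and $x=y$ gives $c=c^*$. Thus $E(e,-v)u=E(e,\frac12ce)$, and we conclude by (b).
\end{proof}

\begin{definition}
Let $\Gamma(e)$ be the set of $u\in\cE(e)$ such that $u^n\in\Gamma$ for some integer $n$ which is invertible in $k$.
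\end{definition}

If $k=\ZZ/N$, then $\Gamma(e)=\Gamma\cap\cE(e)$, because $E(e,v)^N=1$. If $k=\QQ$, then $\Gamma(e)$ is the isolator of $\Gamma\cap\cE(e)$ in the nilpotent group $\cE(e)$. In both cases it is a subgroup, and it is normalized by the elements of $\Gamma$ which fix $e$.

\section{Generating Eichler transformations by braids}\label{sec:blocks}

A \defn{block} is a closed disc $D\subset U\setminus\{y_0\}$ containing exactly $d$ points of $T$, all in its interior. Its boundary has monodromy $z^d=1$ and so lifts to a closed curve $\tilde c$ in $X$. We fix such a lift and call its class $e\in H$ the \defn{class of the block}. It is isotropic, since distinct lifts of $\partial D$ are disjoint. We will see that it is unimodular if $m>d$. This section is devoted to the following statement.

\begin{theorem}\label{thm:core}
Let $e$ be the class of a block. Assume that
\begin{enumerate}
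\item[(a)] $m\geq2d+1$, or
\item[(b)] $d=2$, $m\geq3$, and the elements $\la v,w\ra$ with $v,w\in e^\perp$ generate $R$ additively.
\end{enumerate}
Then $\Gamma(e)=\cE(e)$.
\end{theorem}

From now on let $m>d$. For a block $D$, let $X_D\subset X$ be the part of $X$ which lies over the complement of the interior of $D$. It is connected: the loops around the points of $T\cap D$ map to $z$, and so does the loop around a point of $T\setminus D$. Let $H_D$ be the $k$-span of the image of $H_1(X_D;\ZZ)$ in $H$. This is an $R$-submodule with $Re\subseteq H_D\subseteq e^\perp$.

\begin{lemma}\label{lem:unit}
Let $x\in H$ be the class of a closed curve in $X$ whose projection meets $D$ in a single embedded arc, separating one point of $T\cap D$ from the others. Then $\la x,e\ra$ is a unit.
\end{lemma}

\begin{proof}
The curve crosses $p^{-1}(\partial D)$ twice, with opposite signs. The arc and a part of $\partial D$ form a loop with monodromy $z^{\pm1}$. So if the curve enters through $g\tilde c$, it leaves through $gz^{\pm1}\tilde c$. Hence $\la x,e\ra=\pm g(1-z^{\pm1})$.
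\end{proof}

\begin{lemma}\label{lem:pair}
A disc in $U\setminus\{y_0\}$ with exactly $d+1$ points of $T$, all in its interior, contains two blocks whose classes $e,f$ satisfy $\la f,e\ra\in R^\times$.
\end{lemma}

\begin{proof}
Place the points in a row and take round discs about the first $d$ and the last $d$ of them. Now apply Lemma \ref{lem:unit}.
\end{proof}

Multiplying $f$ by a unit does not change $\cE(f)$, so we may assume $\la f,e\ra=1$. We then call $(e,f)$ a \defn{hyperbolic pair of blocks}. Every block is the first member of such a pair, and $H$ is the direct sum of $Re\oplus Rf$ and its orthogonal complement.

\begin{proposition}\label{prop:push}
Let $D$ be a block with class $e$. For every $v\in H_D$ there is $a\in R$ with $E(e,v+ae)\in\Gamma(e)$.
\end{proposition}

\begin{proof}
After multiplying $v$ by an integer which is invertible in $k$, we may assume that it comes from $H_1(X_D;\ZZ)$.

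Let $U'$ be the surface obtained from $U\setminus T$ by filling in the points of $T\cap D$. Attaching a disc $g\tilde D$ to each curve $g\tilde c$ turns $X_D$ into a connected $G$-cover $X'\to U'$. Represent the image of $v$ in $H_1(X';\ZZ)$ by a loop $\tilde\gamma$ which is based at the centre of $\tilde D$ and avoids the fibre over $y_0$. Choose a compactly supported isotopy $h_t$ of $U'\setminus\{y_0\}$ with $h_0=\mathrm{id}$ which drags $D$ along the projection of $\tilde\gamma$ and ends with the identity on $D$. It moves $T$ along a pure braid.

Lift $h_t$ to a $G$-equivariant isotopy $\tilde h_t$ of $X'$ starting at the identity. As $\tilde\gamma$ is closed, $\tilde h_1$ is the identity on $\tilde D$, and hence on every $g\tilde D$. So its restriction to $X_D$ extends by the identity to a homeomorphism $u$ of $X$. This map covers $h_1$, commutes with $G$ and fixes the fibre over $y_0$. Hence the braid lies in $\cB_\varphi$, and $u$ acts on $H$ as an element of $\Gamma$.

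Let $x$ be a cycle in $X$ transverse to $p^{-1}(\partial D)$, and let $x_0$ be its part in $X_D$. Then $u(x)-x=\tilde h_1(x_0)-x_0$ is a cycle in $X_D$. In $X'$ the isotopy makes it homologous to the signed sum of the paths traced by the boundary points of $x_0$. A point of $g\tilde c$ traces a loop freely homotopic to $g\tilde\gamma$, and the signed number of boundary points on $g\tilde c$ is $\pm x\cdot g\tilde c$. Therefore
$$u(x)-x=\pm\sum_{g\in G}(x\cdot g\tilde c)\,gv\quad\text{in }H_1(X';\ZZ).$$
The sign depends only on conventions, and reversing $\tilde\gamma$ if necessary we may take it to be $+$. The kernel of $H_1(X_D;\ZZ)\to H_1(X';\ZZ)$ is generated by the curves $g\tilde c$. So $u(x)\in x+\la x,e\ra v+Re$ in $H$. By Proposition \ref{prop:homology}(a) this holds for all $x\in H$, and Lemma \ref{lem:eichler}(c) applies.
\end{proof}

\begin{lemma}\label{lem:outside}
Suppose that the elements $\la w,v\ra$ with $v,w\in H_D$ generate $R$ additively. Then
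$$S(e):=\{v\in e^\perp\mid E(e,v)\in\Gamma(e)\}$$
is a $k$-submodule which contains $H_D$.
\end{lemma}

\begin{proof}
Taking commutators of the elements given by Proposition \ref{prop:push}, we get $\la w,v\ra e\in S(e)$ for all $v,w\in H_D$. The map $a\mapsto E(e,ae)$ is a homomorphism, so $Re\subseteq S(e)$. Lemma \ref{lem:eichler}(b) now shows that $S(e)$ is an additive subgroup. It is closed under division by integers which are invertible in $k$. It contains $H_D$ by Proposition \ref{prop:push}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Let $D$ be the block. Choose the generators of $\pi$ so that $\tau_1,\dots,\tau_d$ each enter $D$ once and the others avoid $D$. Let $x_i\in H$ be the basis element given by $\tau_i\tau_m^{-1}$.

Assume (b). All basis elements other than $x_1,x_2$ lie in $H_D$. So does $x_1-x_2=\tilde\tau_1+z\tilde\tau_2$, which is the class of a lift of $\partial D$. Thus $H=H_D+Rx_1$. By Lemma \ref{lem:unit}, $\la x_1,e\ra$ is a unit, so $e^\perp=H_D$. Lemma \ref{lem:outside} gives the assertion.

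Assume (a). Choose a block $D'$ disjoint from $D$, with class $e'$. We may suppose that $\tau_{d+1},\dots,\tau_{2d}$ each enter $D'$ once and that the other generators avoid $D'$. As $m>2d$, the loop $\tau_m$ avoids both blocks. So each basis element in Proposition \ref{prop:homology}(a) avoids one of them, and
\begin{equation}\label{eq:sum}
H=H_D+H_{D'}.
\end{equation}
The module $H_D$ contains $e'$ and $x_{d+1}$. By Lemma \ref{lem:unit} it contains an element $v$ with $\la v,e'\ra=1$. Hence Lemma \ref{lem:outside} applies to $D$, and by symmetry also to $D'$.

Let $w\in H_{D'}\cap e^\perp$. Then $u:=E(e',nw)$ lies in $\Gamma$ for some integer $n$ which is invertible in $k$. It fixes $e$, because $e$ is orthogonal to $e'$ and to $w$. So $u$ preserves $S(e)$ by Lemma \ref{lem:eichler}(a). We have
$$u(v)\in v+nw+Re'\subseteq nw+H_D.$$
Since $v\in H_D\subseteq S(e)$, it follows that $w\in S(e)$. Finally $H_D\subseteq e^\perp$, so \eqref{eq:sum} gives
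$$e^\perp=H_D+(H_{D'}\cap e^\perp)\subseteq S(e).\qedhere$$
\end{proof}

\section{The Hurwitz action in affine groups}\label{sec:hurwitz}

Here we prove Theorem \ref{thm:hurwitz}. Let $N$ be the exponent of $M$, let $k=\ZZ/N$ and let $R=kG/(\Phi_d(z))$.

Lifts of $\varphi$ to $M\rtimes G$, up to conjugation by $M$, correspond to classes $\xi\in H^1(U\setminus T;M)=\Hom_R(H,M)$. The fixed point condition says that $\xi\in P(M)$. By Proposition \ref{prop:homology}(a) the translations in the image of a lift form the submodule $\xi(H)$. So $\Lift(\varphi,M)$ is the set of surjective elements of $P(M)$, and $\cB_\varphi$ acts on it by precomposition with $\Gamma$.

For $\xi=\sum_j\la-,v_j\ra y_j$ we define the \defn{cup square}
$$\omega(\xi):=\sum_j\xi(v_j)\otimes y_j\in(M\otimes M)_G.$$

\begin{lemma}\label{lem:omega}
The element $\omega(\xi)$ is well defined, antisymmetric and constant on $\Gamma$-orbits.
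\end{lemma}

\begin{proof}
If also $\xi=\sum_i\la-,v_i'\ra y_i'$, then
$$\sum_j\xi(v_j)\otimes y_j=\sum_{i,j}y_i'\otimes\la v_j,v_i'\ra^*y_j=-\sum_iy_i'\otimes\xi(v_i').$$
This proves the first two claims. The third holds because $\Gamma$ consists of isometries.
\end{proof}

As $|M|$ is odd, we identify the antisymmetric tensors with $(\Lambda^2M)_G$. Since $m\geq2r(d+1)$, Lemma \ref{lem:pair} applied to disjoint discs gives mutually orthogonal hyperbolic pairs of blocks $(e_i,f_i)$, $1\leq i\leq2r$. By Theorem \ref{thm:core}, $\Gamma$ contains all $\cE(e_i)$ and $\cE(f_i)$. Let $W$ be the orthogonal complement of the first $r$ pairs, and fix generators $x_1,\dots,x_r$ of the abelian group $M$. The first step of the next proof is familiar from the classification of abelian group actions on surfaces \cite{Edm82}.

\begin{proposition}\label{prop:normal}
Every orbit in $\Lift(\varphi,M)$ contains an element $\xi$ with $\xi(W)=0$ and $\xi(e_i)=x_i$ for $1\leq i\leq r$.
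\end{proposition}

\begin{proof}
The Eichler transformations include the elementary symplectic matrices in the $4r$ vectors $e_i,f_i$. So $\Gamma$ contains the image of $\Sp_{4r}(\ZZ)$. On the lattice $\ZZ^{4r}$ with this basis, a given $\xi$ has the form $\sum_{j=1}^r\la-,u_j\ra x_j$ with $u_j\in\ZZ^{4r}$. The symplectic group is transitive on primitive vectors, so by induction it can move $u_1,\dots,u_r$ into the span of the last $r$ pairs. Hence we may assume $\xi(e_i)=\xi(f_i)=0$ for $i\leq r$. Then $\xi(W)=M$.

For each $i\leq r$ choose $v_i\in W$ with $\xi(v_i)=-x_i$, and replace $\xi$ by $\xi\circ E(f_i,v_i)=\xi-\la-,f_i\ra x_i$. Afterwards $\xi(e_i)=x_i$ for all $i\leq r$.

As $\xi\in P(M)$, its restriction to $W$ is $\sum_{i\leq r}\la-,w_i\ra x_i$ for suitable $w_i\in W$. Composing with $E(e_i,-w_i)$ subtracts the $i$-th term from this restriction and changes no $\xi(e_j)$. Doing so for all $i\leq r$ gives $\xi(W)=0$.
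\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hurwitz}]
The elements described in Proposition \ref{prop:normal} are the maps
$$\xi=\sum_{i\leq r}\bigl(\la-,e_i\ra y_i-\la-,f_i\ra x_i\bigr),\qquad y_i\in M,$$
and $\omega(\xi)=\sum_i(x_i\otimes y_i-y_i\otimes x_i)$. So every antisymmetric tensor occurs.

Let $\xi$ and $\xi'$ be two such maps, given by $(y_i)$ and $(y_i')$, with $\omega(\xi)=\omega(\xi')$. Put $F=\bigoplus_{i\leq r}Re_i$, and let $K$ be the kernel of the surjection $\xi\colon F\to M$. Choose $\beta\in(F\otimes F)_G$ with
$$(1\otimes\xi)(\beta)=\sum_ie_i\otimes(y_i'-y_i).$$
Write $\beta\mapsto\beta^t$ for the exchange of the two factors. The assumption says that $(\xi\otimes\xi)(\beta-\beta^t)=0$. By right exactness, $\beta-\beta^t=\kappa_1+\kappa_2^t$ with $\kappa_1,\kappa_2$ in the image of $F\otimes K$. Antisymmetrizing gives $\beta-\beta^t=\kappa-\kappa^t$ for $\kappa=\frac12(\kappa_1-\kappa_2)$. Replacing $\beta$ by $\beta-\kappa$, we may therefore assume $\beta=\beta^t$.

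Write $\frac12\beta=\sum_ie_i\otimes u_i$ with $u_i\in F$, so that $\beta=\sum_i(e_i\otimes u_i+u_i\otimes e_i)$. Put $u=\prod_iE(e_i,u_i)\in\Gamma$. As the form vanishes on $F$, we obtain
$$\xi\circ u-\xi=\sum_i\bigl(\la-,e_i\ra\xi(u_i)+\la-,u_i\ra\xi(e_i)\bigr)=\sum_i\la-,e_i\ra(y_i'-y_i)=\xi'-\xi.\qedhere$$
\end{proof}

\section{Proof of the main results}\label{sec:main}

Let $k=\QQ$ or $k=\FF_\ell$, and let $L$ be as in Theorem \ref{thm:arith} or \ref{thm:modl}, with monodromy group $G$. Let $R$ be the image of $kG$ in $\End_k(L\oplus L^\vee)$. It is semisimple, and $*$ is the adjoint for the natural symmetric form on $L\oplus L^\vee$. Fix a hyperbolic pair of blocks $(e,f)$. The proof has three steps:
\begin{itemize}
\item The hypothesis of Theorem \ref{thm:core} holds for $e$ and $f$.
\item The groups $\cE(e)$ and $\cE(f)$ act as the unipotent radicals of opposite parabolic subgroups of $\bS$.
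\item Known generation theorems apply to these unipotent radicals.
\end{itemize}

The first step needs an argument only if $d=2$ and $m\in\{3,4\}$.

\begin{lemma}\label{lem:small}
Let $d=2$ and $m\geq3$. Suppose that $G$ does not act through $\{\pm1\}$ on any simple $R$-module. Then the elements $\la v,w\ra$ with $v,w\in e^\perp$ generate $R$ additively.
\end{lemma}

\begin{proof}
They generate a two-sided ideal. Assume that it is proper, and choose a simple module $M$ over $R\otimes\bar k$ which it annihilates. Let $r=\dim_{\bar k}M$. If $w$ is orthogonal to $e$ and $f$, then $\la-,w\ra x=0$ for all $x\in M$. So $\dim P(M)\leq2r$ by Proposition \ref{prop:homology}(b).

Let $h_1,\dots,h_n$ be the local monodromies of $M$ along $B$, and let $g_Y$ be the genus of $Y$. The cohomology of $j_*M$ vanishes in degrees $0$ and $2$, so the Euler characteristic gives
$$\dim P(M)=(2g_Y-2+m)r+\sum_i\rk(h_i-1).$$
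Hence $g_Y=0$ and $\sum_i\rk(h_i-1)\leq(4-m)r$. The image of $G$ is generated by $-1$ and the $h_i$. By hypothesis some $h_i$ is nontrivial, so $m=3$, and we may choose the $h_i$ with $h_1\cdots h_n=-1$.

The sum of the spaces $M_i=(h_i-1)M$ is a nonzero submodule. Comparing dimensions, we get $M=\bigoplus_iM_i$. Let $\epsilon_i$ be the projection onto $M_i$. From
$$-2=h_1\cdots h_n-1=\sum_i(h_i-1)h_{i+1}\cdots h_n$$
we read off $(h_i-1)h_{i+1}\cdots h_n=-2\epsilon_i$. Descending induction on $i$ yields $h_i=1-2\epsilon_i$. So each $M_i$ is a submodule, and therefore each $h_i$ is $\pm1$. This is a contradiction.
\end{proof}

The same holds for $f$. Thus $\Gamma(e)=\cE(e)$ and $\Gamma(f)=\cE(f)$ in all cases of Theorems \ref{thm:arith} and \ref{thm:modl}.

Let $V$ be the quotient of $H$ by the radical of the form. As $R$ is semisimple, Proposition \ref{prop:homology}(b) gives $P(M)=\Hom_R(V,M)$ for every $R$-module $M$. The module $L\oplus L^\vee$ is faithful. So Morita equivalence and the formula for the cup product identify $\bI$ with the group of $R$-linear isometries of $V$. From now on we regard $\Gamma$ as a subgroup of $\bI(k)$.

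Write $R=\prod_iR_i$, where each $R_i$ is either simple and stable under $*$, or a product of two simple algebras exchanged by $*$. Accordingly $V=\bigoplus_iV_i$ and $\bS=\prod_i\bS_i$. Let $M$ be a simple module over $R_i\otimes\bar k$. Then $\bS_i$ is the restriction of scalars, from the field of $*$-invariant central elements of $R_i$, of a form of $\SO(P(M))$, $\Sp(P(M))$ or $\SL(P(M))$. The three cases occur when $M$ is symplectic, orthogonal or not self-dual, respectively.

\begin{lemma}\label{lem:parabolic}
Each $\bS_i$ is almost $k$-simple. The stabilizers of $R_ie$ and $R_if$ in $\bS_i$ are proper opposite parabolic $k$-subgroups. If $\mathbf N_i^+$ and $\mathbf N_i^-$ are their unipotent radicals, then the images of $\cE(e)$ and $\cE(f)$ in $\bI(k)$ are $\prod_i\mathbf N_i^+(k)$ and $\prod_i\mathbf N_i^-(k)$.
\end{lemma}

\begin{proof}
Write $V_i=R_ie\oplus R_if\oplus W_i$ with $W_i$ orthogonal to $e$ and $f$. The values of the form on $e^\perp$ generate $R$, by Lemma \ref{lem:small} or by the proof of Theorem \ref{thm:core}(a). So $W_i\neq0$, that is $\dim P(M)>2\dim M$. If $M$ is symplectic, this gives $\dim P(M)\geq5$. Hence the classical groups which occur are almost simple.

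The submodules $R_ie$ and $R_if$ are nonzero, totally isotropic and dual to each other, so their stabilizers are proper opposite parabolic subgroups. The group $\prod_i\mathbf N_i^+(k)$ consists of the isometries $u$ acting trivially on $Re$, $e^\perp/Re$ and $V/e^\perp$. Eichler transformations do so. Conversely, such a $u$ satisfies $u(x)\in x+\la x,e\ra(u(f)-f)+Re$. So it is an Eichler transformation by Lemma \ref{lem:eichler}(c), whose proof applies to $V$ as well. The argument for $f$ is the same.
\end{proof}

\begin{lemma}\label{lem:rank}
In the situation of Theorem \ref{thm:arith}, each $\bS_i$ has real rank at least $2$.
\end{lemma}

\begin{proof}
In case (a) let $e'$ and $v$ be as in the proof of Theorem \ref{thm:core}. Since $\la v,e\ra=0$ and $\la v,e'\ra=1$, we have a flag $R_ie\subset R_ie\oplus R_ie'$ of free totally isotropic submodules. So the proper parabolic subgroup of Lemma \ref{lem:parabolic} is not minimal, and already the $\QQ$-rank is at least $2$.

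In case (b) consider the Levi subgroup of $\bS_i$ which preserves $R_ie$ and $R_if$. As an algebraic group it surjects onto $\GL_1(R_i)$, because $W_i\neq0$ allows us to correct the determinant. The real rank of $\GL_1(R_i)$ is at least $2$ unless $R_i\otimes\RR$ is $\RR$, $\CC$ or Hamilton's quaternions. In these three cases an order in $R_i$ has only finitely many units. Then $L$ has a summand with finite monodromy, which is excluded.
\end{proof}

We quote two generation theorems. Part (a) is due to Raghunathan \cite{Rag92} and Venkataramana \cite{Ven94}; for this formulation see \cite[Proposition 4.10]{BM20}. Part (b) is contained in \cite[Proposition 6.2]{BT73}.

\begin{theorem}\label{thm:generation}
Let $\mathbf G$ be a connected semisimple almost $k$-simple group, and let $\mathbf N^+$ and $\mathbf N^-$ be the unipotent radicals of two proper opposite parabolic $k$-subgroups.
\begin{enumerate}
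\item[(a)] If $k=\QQ$ and $\mathbf G$ has real rank at least $2$, then any subgroups of finite index in $\mathbf N^+(\ZZ)$ and in $\mathbf N^-(\ZZ)$ together generate a subgroup of finite index in $\mathbf G(\ZZ)$.
\item[(b)] If $k$ is finite, then the group generated by $\mathbf N^+(k)$ and $\mathbf N^-(k)$ contains all unipotent elements of $\mathbf G(k)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
By Theorem \ref{thm:core} and Lemma \ref{lem:parabolic}, every element of $\mathbf N_i^\pm(\QQ)$ has a positive power in $\Gamma$. The groups $\mathbf N_i^\pm(\ZZ)$ are finitely generated and nilpotent, so they meet $\Gamma$ in subgroups of finite index. By Lemma \ref{lem:rank} and Theorem \ref{thm:generation}(a), $\Gamma\cap\bS_i(\ZZ)$ has finite index in $\bS_i(\ZZ)$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modl}]
By Theorem \ref{thm:core} and Lemma \ref{lem:parabolic}, $\Gamma$ contains all $\mathbf N_i^\pm(\FF_\ell)$. Apply Theorem \ref{thm:generation}(b) to each $\bS_i$. In the orthogonal case the unipotent elements generate $\Omega$.
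\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:selmer}]
The passage from monodromy to moments is the usual one, as in \cite{EL23}. The spaces $P=P(A_f[\ell])$ are the geometric fibres of a lisse sheaf $\mathcal P$ on $F_m$. The Weil pairing and the cup product give it a nondegenerate symmetric form, so its arithmetic monodromy group lies in $\mathrm O(P)$. The bound on $s$ gives $m\geq3$ and $\dim P\geq2(m-2)\dim A\geq2s+2$.

We first show that the geometric monodromy group contains $\Omega(P)$. Lift the geometric points of $B$ to the Witt vectors of $\bar\FF_q$. The tame sheaf $A[\ell]$ lifts, with the same geometric monodromy group \cite[Exp.~XIII]{SGA1}. Its twists are tame too, so $\mathcal P$ lifts to a lisse sheaf whose formation commutes with base change. Pull this sheaf back to the space of ordered zeros of $f$. That space is the complement of a relative normal crossings divisor in a smooth proper scheme, namely in a fibre of $\overline{\mathcal M}_{0,|B|+m}\to\overline{\mathcal M}_{0,|B|}$. (Here $|B|\geq3$, because $A[\ell]$ is tame with nonabelian monodromy.) By the tame specialization theorem (\cite[Exp.~XIII]{SGA1}, \cite[8.17]{Kat90}), the geometric monodromy groups on the special and the generic fibre coincide. On the generic fibre we apply Theorem \ref{thm:modl}(b) and Remark \ref{rem:scalar}.

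By the assumption on the component groups, $\Sel_\ell(A_f)=H^1(\PP^1_{\FF_{q^n}},j_*A_f[\ell])$, see \cite{Ces16}. As $A_f[\ell]$ has no geometric invariants, this is the fixed space of Frobenius on $P$. So the sum in the corollary counts the $\FF_{q^n}$-points of the finite \'etale cover of $F_m$ with fibre $P^s$.

Any $s$ vectors in $P$ are orthogonal to a nondegenerate plane, and so are fixed by reflections of both spinor classes. Hence $\Omega(P)$ and $\mathrm O(P)$ have the same orbits on $P^s$. These orbits therefore correspond to the geometric components of the cover, and every component is defined over $\FF_q$. By the Lang--Weil estimate the limit is the number of orbits. By Witt's theorem an orbit is determined by the kernel of the associated map $\FF_\ell^s\to P$ and the symmetric form induced on the quotient. All such data occur, since $P$ has Witt index at least $s$. So the number of orbits is
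$$\sum_{j=0}^s\binom sj_{\!\ell}\,\ell^{j(j+1)/2}=\prod_{i=1}^s(1+\ell^i).\qedhere$$
\end{proof}

\begin{remark}
We do not determine $\Gamma$ at the primes dividing $2d$, and the topological method says nothing about wildly ramified sheaves. For $d>2$ we do not know the least $m$ for which Theorem \ref{thm:arith} holds. For $d=2$ the bound in part (b) is optimal, as the following example shows.
\end{remark}

\begin{example}\label{ex:two}
Let $U=\CC^\times$ and $d=m=2$. Let $L_0=\QQ^2$, with monodromy $-\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ around $0$. Its eigenvalues are $-\eta^{\pm1}$, where $\eta=(3+\sqrt5)/2$. So $L=L_0\otimes K_f$ is irreducible and integral, with infinite monodromy. Over $\RR$ it is the sum of a rank one system $M$ and its dual. We have $\dim P(M)=2$ and $\bS(\RR)=\SL(P(M))$.

The pure braid group of two points in $\CC^\times$ is the product of an infinite cyclic group, which acts on $P(M)$ by scalars, and a free group of rank two. The latter is generated by three loops with product one, in which the first point encircles $0$, $\infty$ and the second point. They act by pseudo-reflections with determinants $\eta^{\pm1}$, $\eta^{\mp1}$ and $1$, see \cite[\S9]{DM86}. Rescaled to lie in $\SL_2(\RR)$ and to have product one, they have traces $\sqrt5$, $\sqrt5$ and $\pm2$.

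With the sign $+$, the commutator of the first two has trace $2$, so the group is reducible. With the sign $-$, it is a Fuchsian group uniformizing a sphere with one cusp and two funnels \cite{Gol09}. In neither case does the projective image of $\Gamma$ contain a lattice. Hence $\Gamma$ contains no subgroup of finite index in $\bS(\ZZ)$.
\end{example}

\end{document}
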